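\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RA}{\textsc{RandomAscent}}
\newcommand{\M}{\mathcal{M}}

\title{How far beyond conditionally-smooth landscapes\\ is local search efficient?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a single-peaked fitness landscape, local search can stop only at the optimum, but it may take a long time to get there.
Kaznatcheev and Vazquez Alferez proved that random ascent and all poly-bypass algorithms are fast on conditionally-smooth landscapes, whose Boolean variables settle one at a time.
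They asked if this extends to larger domains, and to sign-dependence graphs with strongly connected components of size at most $D$.
We show that it does: on $n$ variables with domains of size $d$, these algorithms stop within $d^D\,\mathrm{poly}(n)$ steps.
We then drop the bound on components and study directed valued constraint satisfaction problems (VCSPs), which are the quadratic functions with one peak on every subcube.
Random ascent takes $n^{O(\sqrt{n\Delta})}$ expected steps on every directed VCSP of maximum degree $\Delta$, even if $\sqrt n$ variables are exempt from the degree bound.
Both results are close to optimal.
There are directed VCSPs on which a poly-bypass algorithm takes $2^{\Omega(n)}$ steps, and ones with $\Delta=5$ and $\sqrt n$ exempt variables on which random ascent takes $2^{\Omega(\sqrt n)}$ steps.
These instances become conditionally-smooth when a single variable is fixed.
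Finally, on general semismooth landscapes random ascent can take $2^{\Omega(n)}$ steps.
This improves Hansen and Zwick's lower bound of $2^{\Omega(\sqrt{n\log n})}$ for Random-Edge on acyclic unique sink orientations, and is optimal up to the constant in the exponent.
\end{abstract}

\section{Introduction}

A local search algorithm keeps replacing its current assignment by a fitter adjacent one.
It is \emph{effective} if it ends at a good assignment and \emph{efficient} if it ends soon~\cite{KV}.
Effectiveness is automatic on \emph{semismooth} fitness landscapes, which have exactly one peak on each face of the hypercube~\cite{Kaz19}.
These are also studied as completely unimodal functions~\cite{HSLW} and as acyclic unique sink orientations~\cite{SW}.
Efficiency is not automatic.

If a semismooth landscape on $n$ bits is a black box, then its peak can be found with $e^{O(\sqrt n)}$ expected queries~\cite{Gar,HZ26}, and $n^{\Omega(\log n)}$ queries are necessary~\cite{BDM}.
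Simple algorithms can do much worse than the best ones.
Round-robin and other history-based rules can take exponentially many steps~\cite{AF,Tho}.
For \RA, which picks an improving move uniformly at random and is also called Random-Edge, Matou\v{s}ek and Szab\'o~\cite{MS} proved a lower bound of $2^{\Omega(n^{1/3})}$.
Hansen and Zwick~\cite{HZ16} raised it to $2^{\Omega(\sqrt{n\log n})}$, still far from the upper bound of $O(1.8^n)$~\cite{HPZ}.

Positive results come from the structure of a valued constraint satisfaction problem (VCSP) that represents the landscape.
All ascents are short for binary Boolean constraints that form a tree~\cite{KCJ}, although pathwidth three already allows all ascents from some assignment to be exponentially long~\cite{KVol}.
Steepest ascent and \RA{} are fixed-parameter tractable in the vertex cover number~\cite{Kaz26}.
Closest to our work, Kaznatcheev and Vazquez Alferez~\cite{KV} introduced \emph{conditionally-smooth} landscapes.
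Steepest ascent can be slow on these~\cite{KV,KV25}, but \RA{} is fast.
So is every \emph{poly-bypass} algorithm, meaning one that never passes over an improving variable for more than polynomially many consecutive steps.

Conditional smoothness requires Boolean variables that settle one at a time.
The authors of~\cite{KV} ask about larger domains, and ask whether local search is fixed-parameter tractable in the size of the largest strongly connected component of the sign-dependence graph.
They also identify the binary Boolean VCSPs with semismooth landscapes and call them \emph{directed}.
They expect local search to be inefficient on directed VCSPs, but give neither an upper bound for this class nor an instance that is hard for \RA{} or for a poly-bypass algorithm.
Our question is therefore: \emph{how quickly does efficiency decay as variables are allowed to depend on each other in cycles?}

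\section{Summary of Results}

In Section~\ref{sec:block} we let variables with domains of size $d$ settle in blocks of size at most $D$.
On these \emph{block-smooth} landscapes, \RA{} and all poly-bypass algorithms stop within $d^D\,\mathrm{poly}(n)$ steps (Theorem~\ref{thm:block}).
Conditionally-smooth landscapes have $d=2$ and $D=1$.
Strongly connected components can serve as blocks, so both questions from~\cite{KV} have positive answers.
This part is a short extension of the induction in~\cite{KV}.

One would like to remove the dependence on $D$ altogether, at least for directed VCSPs.
The rest of the paper shows how much of this is possible.
In Section~\ref{sec:upper} we bound \RA{} on directed VCSPs with no assumption on components or weights.
If deleting $h$ variables leaves maximum degree $\Delta$, then it takes $2^h n^{O(\sqrt{n\Delta})}$ expected steps (Theorem~\ref{thm:upper}).
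This is subexponential for every directed VCSP with $o(n^2/\log^3 n)$ constraints.\footnote{The algorithms of~\cite{Gar,HZ26} have better worst-case bounds. As in~\cite{KV}, our aim is to understand a fixed simple algorithm.}

In Section~\ref{sec:directed} we show that no polynomial bound holds, even one variable away from conditional smoothness.
On suitable directed VCSPs, a poly-bypass algorithm takes $2^{\Omega(n)}$ steps and \RA{} takes $2^{\Omega(\sqrt n)}$ steps (Theorem~\ref{thm:directed}).
The second bound matches Theorem~\ref{thm:upper} up to a logarithmic factor in the exponent.
In Section~\ref{sec:semismooth} we show that the subexponential bound depends on the representation: on general semismooth landscapes \RA{} can take $2^{\Omega(n)}$ steps (Theorem~\ref{thm:semismooth}).

The table gives the resulting worst cases for Boolean landscapes whose components have size at most $D$, ignoring factors polynomial in $n$.
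Here \emph{sparse} means that each component has maximum degree at most $5$ after deleting $\sqrt D$ of its variables.
The lower bounds follow by padding instances on at most $D$ variables with independent variables.

\begin{center}
\begin{tabular}{lll}
\toprule
Landscapes & Algorithm & Worst-case steps\\
\midrule
arbitrary, or semismooth & poly-bypass, \RA & $2^{\Theta(D)}$\\
directed VCSPs & poly-bypass & $2^{\Theta(D)}$\\
sparse directed VCSPs & \RA & between $2^{\Omega(\sqrt D)}$ and $2^{O(\sqrt D\log D)}$\\
\bottomrule
\end{tabular}
\end{center}

\noindent We do not determine the exponent for \RA{} on dense directed VCSPs.

\section{Effectiveness from semismooth landscapes to directed VCSPs}

There are $n$ variables, each with at most $d$ values. Outside Section~\ref{sec:block} they are Boolean.
A \emph{fitness landscape} is an integer-valued function $f$ on assignments.
A \emph{move} changes one variable, its \emph{gain} is the change in $f$, and it is \emph{improving} if the gain is positive.
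The set $\phi^+(x)$ contains the variables that have an improving move at $x$, and $x$ is a \emph{peak} if this set is empty.
An \emph{ascent} is a sequence of improving moves. It is \emph{direct} if no variable moves twice.

\begin{definition}
An ascent is \emph{$p$-bypass} if no variable is both unchanged and in $\phi^+$ throughout $p$ consecutive steps, endpoints included.
An algorithm is \emph{poly-bypass} if, for some polynomial $p(n)$, it always follows a $p(n)$-bypass ascent.
\end{definition}

\noindent A Boolean variable leaves $\phi^+$ when it moves, so for $d=2$ this is the notion of~\cite{KV}.

A \emph{face} is obtained by fixing some variables; the others are \emph{free}.
A Boolean landscape is \emph{semismooth} if each face has exactly one peak.
That peak is then strictly fitter than all other assignments in the face.
A Boolean variable \emph{prefers} the value that gives higher fitness when the other variables are held fixed.

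\begin{proposition}[\cite{HSLW,Kaz19}]\label{prop:known}
\leavevmode
\begin{enumerate}
\item[(a)] A Boolean landscape in which adjacent assignments never have equal fitness is semismooth if and only if it has no \emph{reciprocal sign epistasis}: there is no assignment at which, for two variables, flipping either one changes the preference of the other.
\item[(b)] In a semismooth landscape, there is a direct ascent from any assignment in a face to the peak of that face.
\end{enumerate}
\end{proposition}

A binary Boolean VCSP implements $f(x)=\sum_i c_ix_i+\sum_{i<j}c_{ij}x_ix_j$ with integer weights.
Its \emph{constraint graph} has an edge $\{i,j\}$ whenever $c_{ij}\ne0$.
We call it \emph{directed} if $f$ is semismooth. For instances without ties between adjacent assignments, this is equivalent to the definition by arcs in~\cite{KV}.

Finally, a Boolean landscape is \emph{conditionally-smooth}~\cite{KV} if there are an assignment $x^*$ and an order on the variables such that each variable $i$ prefers $x_i^*$ whenever all earlier variables agree with $x^*$.

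\section{Efficient local search in block-smooth landscapes}\label{sec:block}

Call a nonempty set $B$ of free variables \emph{closed} in a face $F$ if, for $x\in F$, the set of improving moves of variables in $B$ depends only on the restriction $x[B]$.
These moves then define a digraph $G_B$ on the assignments to $B$.
It is acyclic, because along its arcs $f$ increases for any fixed values of the other variables.

\begin{definition}
A landscape is \emph{$D$-block-smooth} on a face $F$ if $F$ has no free variables, or if there is a closed set $B$ with $|B|\le D$ such that, for every sink $y$ of $G_B$, the landscape is $D$-block-smooth on the subface $x[B]=y$.
It is $D$-block-smooth if this holds with all variables free.
\end{definition}

Such a landscape may have many peaks.
A conditionally-smooth landscape is $1$-block-smooth: take its variables in order.
The \emph{sign-dependence graph} has an arc $j\to i$ if changing $x_j$ can change the set of improving moves of $i$.
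Each of its strongly connected components is closed once the components before it in a topological order are fixed.
So a landscape whose components have size at most $D$ is $D$-block-smooth.

\begin{theorem}\label{thm:block}
Let $f$ be $D$-block-smooth with domains of size at most $d$, and put $\Lambda=\frac nD(d^D-1)$.
\begin{enumerate}
\item[(a)] Every $p$-bypass ascent has at most $p\Lambda$ steps.
\item[(b)] From any assignment, \RA{} takes at most $dn\Lambda$ expected steps.
\item[(c)] If \RA{} takes at most $\mu$ expected steps on each digraph $G_B$ of the decomposition, from any start, then it takes at most $dn^2\mu$ expected steps on $f$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $B$ be the first block.
Along any ascent $x[B]$ follows a path in $G_B$, so it changes at most $d^{|B|}-1\le\frac{|B|}D(d^D-1)$ times.
Suppose that $x[B]$ is not a sink.
Then some variable of $B$ stays in $\phi^+$ until $x[B]$ changes, so a $p$-bypass ascent changes $x[B]$ within $p$ steps.
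\RA{} chooses among at most $dn$ moves, so it changes $x[B]$ within $dn$ expected steps, and does so along a uniformly random arc of $G_B$.
Once $x[B]$ is a sink, no variable of $B$ has an improving move anywhere in the corresponding subface.
The rest of the ascent stays in that subface, and all three bounds follow by induction on the number of free variables.
\end{proof}

For $d=2$ and $D=1$, part (a) is the poly-bypass theorem of~\cite{KV}.\footnote{That theorem is stated with the Hamming distance to the peak in place of $n$, but the distance does not suffice. Let $x_1$ prefer $0$ and let $x_{i+1}$ prefer the value of $x_i$. Start at $10\ldots0$, at distance one from the peak, and update the variables cyclically in the order $n,\dots,1$. This ascent is $n$-bypass and has $2n-1$ steps.}
Similar inductions are familiar for acyclic Boolean networks~\cite{Rob} and for iterated dominance in games~\cite{NSVZ}.
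Part (c) transfers any bound for \RA{} to a bound in terms of components.
It applies to the vertex cover bound of~\cite{Kaz26} and to the bound that we prove next.

\section{Subexponential local search in directed VCSPs}\label{sec:upper}

\begin{theorem}\label{thm:upper}
Suppose that the constraint graph of a directed VCSP on $n\ge2$ variables has maximum degree at most $\Delta\ge1$ after deleting a set $H$ of $h$ variables.
From any assignment, \RA{} finds the peak in $2^hn^{O(\sqrt{n\Delta})}$ expected steps.
\end{theorem}

We may assume $\Delta\le n-1$. Put $k=\lceil\sqrt{n\Delta}\,\rceil\ge2$, and let
\[
\epsilon(x)=\max\{f(y)-f(x) : y\text{ differs from $x$ in at most $2k$ variables}\}.
\]
Within $2k$ steps, \RA{} gains at least $\epsilon(x)$ with probability at least $n^{-2k}$.
The difficulty is that $\epsilon(x)$ can be arbitrarily small compared with the fitness still to be gained.
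We show that, after fixing a few more variables, $x$ is nevertheless almost as fit as the peak of its face.
Few faces arise in this way, and this limits how often $\epsilon(x)$ can be gained.

The first lemma is where the constraints need to be binary.
It reflects the known connection between unique sink orientations and ample sets~\cite{CCMW}.

\begin{lemma}\label{lem:four}
Let $i$ and $j$ be free in a face whose peak has fitness $f^*$.
If each of the four values of $(x_i,x_j)$ occurs in the face with fitness at least $f^*-\delta$, then $|c_{ij}|\le2\delta$.
\end{lemma}

\begin{proof}
Fixing $(x_i,x_j)$ gives four subfaces. Let $v$ be the least fit of their peaks, so $f(v)\ge f^*-\delta$.
Flipping $i$ at $v$ is improving.
Otherwise $v$ would be the peak of the subface that fixes only $j$, and so strictly fitter than another of the four peaks.
Likewise flipping $j$ is improving.
Flipping both also increases fitness, or else the square on $i,j$ through $v$ would have two peaks.
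So all four corners of this square have fitness in $[f^*-\delta,f^*]$.
Their alternating sum is $\pm c_{ij}$.
\end{proof}

\begin{lemma}\label{lem:past}
Let $x$ be an assignment, let $\tau\ge\epsilon(x)$ be positive, and let $A\subseteq[n]\setminus H$.
Suppose that no edge within $A$ has $|c_{ij}|\in(\tau,2n^2\tau]$.
Then there is a family $\mathcal P$ of at most $n$ subsets of $A$, each larger than $(k-1)/\Delta$, with the following property.
If a set $R$ meets every member of $\mathcal P$, then the peak of the face through $x$ with free variables $A\setminus R$ has fitness at most $f(x)+n^3\tau$.
\end{lemma}

\begin{proof}
Call an edge within $A$ \emph{heavy} if $|c_{ij}|>2n^2\tau$. The other edges within $A$ have $|c_{ij}|\le\tau$.
In a sequence of distinct variables of $A$, the \emph{predecessors} of $j$ are its heavy neighbours that occur before it.
The \emph{past} of $j$ consists of $j$ and the pasts of its predecessors.
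Call the sequence \emph{flat} if it has length at most $k$ and flipping any prefix of it from $x$ gives fitness at least $f(x)-n\Delta\tau$.

We claim that $j$ has the same predecessors in all flat sequences that contain it.
Suppose that $i$ is a predecessor of $j$ in $\sigma$ but not in $\sigma'$.
Prefixes of $\sigma$ flip neither variable, only $i$, and both. A prefix of $\sigma'$ flips only $j$.
The face through $x$ whose free variables are those of $\sigma$ and $\sigma'$ has dimension at most $2k$, so its peak has fitness at most $f(x)+\tau$.
Lemma~\ref{lem:four} gives $|c_{ij}|\le2(n\Delta+1)\tau\le2n^2\tau$, a contradiction.
By induction along a sequence, $j$ also has the same past $P_j$ in all flat sequences that contain it.
Let $\mathcal P$ consist of those $P_j$ that are larger than $(k-1)/\Delta$.

Now take a direct ascent from $x$ to the peak of the face in the statement.
Let $Q_j$ be the past of $j$ in this ascent.
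Consider flipping only the variables of $Q_j$ from $x$, in the order of the ascent.
Each of them sees the same values on its heavy neighbours as it did in the ascent.
Its gain therefore changes by at most $\Delta\tau$, and is at least $-\Delta\tau$.
So this subsequence is flat whenever $|Q_j|\le k$.

We show by induction along the ascent that $|Q_j|\le(k-1)/\Delta$.
Since $j$ has at most $\Delta$ predecessors, the inductive hypothesis gives $|Q_j|\le k$.
Hence the subsequence is flat and $Q_j=P_j$.
This set avoids $R$, so it is not in $\mathcal P$, as required.

The variable $j$ is last in its subsequence.
Before its flip the fitness is at least $f(x)-(n-1)\Delta\tau$, and afterwards it is at most $f(x)+\tau$.
So in the ascent, $j$ gains at most $(n\Delta+1)\tau\le n^2\tau$.
The ascent has at most $n$ steps.
\end{proof}

\begin{lemma}\label{lem:count}
If $x^1,\dots,x^N$ are not peaks and $f(x^{t+1})\ge f(x^t)+\epsilon(x^t)$ for all $t<N$, then $N\le2^hn^{O(k)}$.
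\end{lemma}

\begin{proof}
For each power of two $\eta$, form the class of those $x^t$ with $\eta/2<\epsilon(x^t)\le\eta$.
We first bound the number of nonempty classes, by an argument of Goemans (see~\cite{Rad}).
Choose one member from every second nonempty class, say $q$ members in all.
Their values of $\epsilon$ at least double from one to the next, so these values have $2^q$ distinct subset sums.
Each value is a combination of the at most $n^2$ weights with coefficients in $\{0,\pm1\}$.
Hence $2^q\le(2q+1)^{n^2}$, and there are $O(n^2\log n)$ nonempty classes.

Fix a class and put $K=2n^2$.
There are at most $n\Delta\le k^2$ edges outside $H$.
So one of the $k$ intervals $(K^s\eta,K^{s+1}\eta]$ with $0\le s<k$ contains $|c_{ij}|$ for at most $k$ of these edges.
Put $\tau=K^s\eta$, and obtain $A$ from $[n]\setminus H$ by removing one end of each such edge.
Lemma~\ref{lem:past} now applies to every member of the class, with the same $A$ and $\tau$.

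Let $R$ consist of $\lceil2k\ln(2n)\rceil$ independent uniform samples from $[n]$.
It misses a given set larger than $(k-1)/\Delta\ge n/(2k)$ with probability at most $1/(2n)$.
So some choice of $R$ meets all of $\mathcal P$ for at least half of the members of the class.
Each of these members has fitness within $n^3\tau$ of the peak of its face with free variables $A\setminus R$.
There are at most $2^{h+k+|R|}$ such faces.
Any two members of the class differ in fitness by more than $\eta/2$.
The class therefore has at most
$2\cdot2^{h+k+|R|}(2n^3K^k+1)=2^hn^{O(k)}$ members.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Split the run into epochs of $2k$ steps, of which the last may be shorter.
Suppose that an epoch starts at a non-peak $x$, and let $y$ attain $\epsilon(x)$.
Then $y$ is the peak of the smallest face containing $x$ and $y$.
By Proposition~\ref{prop:known}(b), an ascent of length at most $2k$ leads from $x$ to $y$.
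\RA{} follows it with probability at least $n^{-2k}$, and then we call the epoch successful.
The starting points of successful epochs satisfy the hypothesis of Lemma~\ref{lem:count}.
So the expected number of steps is at most $2k\cdot n^{2k}\cdot2^hn^{O(k)}$.
\end{proof}

\begin{corollary}\label{cor:sparse}
On a directed VCSP with at most $M\ge n$ constraints, \RA{} takes $n^{O((nM)^{1/3})}$ expected steps.
If instead each strongly connected component has at most $D\ge2$ variables, and has maximum degree $\Delta$ after deleting $h$ of them, then it takes $n^22^hD^{O(\sqrt{D\Delta})}$ expected steps.
\end{corollary}

\begin{proof}
For the first bound take $\Delta=\lceil(M^2/n)^{1/3}\rceil$, and delete the at most $2M/\Delta$ variables of larger degree.
For the second use Theorem~\ref{thm:block}(c), noting that each face of a directed VCSP is a directed VCSP.
\end{proof}

\section{Inefficient local search in directed VCSPs}\label{sec:directed}

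\begin{theorem}\label{thm:directed}
For all $m\ge2$ and $k\ge1$ there is a directed VCSP on $n=m(522k+5)+1$ variables, with an initial assignment, such that:
\begin{enumerate}
\item[(a)] fixing one particular variable to either value gives a conditionally-smooth landscape, and deleting $7m+1$ variables leaves maximum degree at most $5$;
\item[(b)] if $k=1$, then an $n$-bypass algorithm, namely round-robin updating in a fixed order, takes at least $2^{m-1}=2^{\Omega(n)}$ steps;
\item[(c)] if $k=100m$, then \RA{} takes at least $2^{m-1}=2^{\Omega(\sqrt n)}$ steps with probability $1-2^{-\Omega(m)}$.
\end{enumerate}
\end{theorem}

In case (c) we have $7m+1\le\sqrt n$, so Theorem~\ref{thm:upper} gives an upper bound of $2^{O(\sqrt n\log n)}$ for such instances.

The instance is an $m$-bit counter.
Each bit would gain fitness by turning on, but it is held back while its own \emph{memory} contains a $1$.
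Left alone, a memory empties.
It survives only because every increment of the counter toggles a clock, and each toggle passes the contents of one half of the memory to the other half.
Keeping a walk away from a sink through activity elsewhere is the idea behind~\cite{MS}, and counters with delay gadgets are used in~\cite{FHZ}.
Here we must achieve both with binary constraints and without reciprocal sign epistasis.

Put $\ell=10k$ and $L=250k$. There is one \emph{clock} $a$.
Each level $r\in[m]$ has a \emph{timer} $u_{r,0},\dots,u_{r,2\ell}$, a \emph{reset} $\rho_r$ and a \emph{turn} $\theta_r$.
These are the \emph{control variables}.
Level $r$ also has a memory $\M_r$ with two halves $b\in\{0,1\}$.
Half $b$ consists of \emph{pumps} $v^b_{r,1},\dots,v^b_{r,k}$, a \emph{chain} $y^b_{r,1},\dots,y^b_{r,L}$ and a \emph{reader} $w^b_r$.
Variables with indexes out of range are read as $0$. A memory is \emph{empty} if all its cells are $0$.
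We want the following preferences.
\begin{enumerate}
\item[(R1)] $\rho_r$ prefers $1$ iff $\sum_{s>r}2^s(u_{s,0}-u_{s,2\ell})\ge1$.
\item[(R2)] $u_{r,0}$ prefers $1$ iff $\rho_r=0$ and $\M_r$ is empty.
\item[(R3)] For $i\ge1$, $u_{r,i}$ prefers $1$ iff $\rho_r=0$ and $u_{r,i-1}=1$.
\item[(R4)] $a$ prefers $1$ iff $\sum_s2^s(u_{s,0}-u_{s,\ell})\ge1$.
\item[(R5)] $\theta_r$ prefers $1$ iff $u_{s,2\ell}=1$ for all $s<r$.
\item[(R6)] If $u_{r,0}=1$ or $\theta_r=1$, then all cells of $\M_r$ prefer $0$.
Otherwise let $b$ be the value of $a$.
The cells $v^b_{r,i}$, $y^{1-b}_{r,i}$ and $w_r^{1-b}$ are \emph{blocked} and prefer $0$.
The remaining cells prefer these values:
\[
y^b_{r,i}:\ v^b_{r,i}\vee y^b_{r,i-1}\vee y^b_{r,i-2},\qquad
w^b_r:\ (b\wedge\rho_r)\vee\bigvee_iy^b_{r,i},\qquad
v^{1-b}_{r,i}:\ w^b_r\vee y^{1-b}_{r,i}.
\]
\end{enumerate}

\begin{proposition}\label{prop:build}
Some directed VCSP has the preferences (R1)--(R6) and satisfies Theorem~\ref{thm:directed}(a).
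\end{proposition}

\begin{proof}
For a memory cell $z$, let $\chi_z\in\{a,1-a\}$ indicate that the clock blocks $z$.
List the following quadratic terms in order.
\begin{enumerate}
\item For $r=m,m-1,\dots,1$: first $\rho_r\bigl(2\sum_{s>r}2^s(u_{s,0}-u_{s,2\ell})-1\bigr)$, then $u_{r,0}\bigl(1-2\rho_r-2\sum_{z\in\M_r}z\bigr)$, then $u_{r,i}(2u_{r,i-1}-2\rho_r-1)$ for $i=1,\dots,2\ell$.
\item The term $a\bigl(2\sum_s2^s(u_{s,0}-u_{s,\ell})-1\bigr)$, and the terms $\theta_r\bigl(1-2\sum_{s<r}(1-u_{s,2\ell})\bigr)$.
\item The single term $-\sum_r\sum_{z\in\M_r}z(\theta_r+\chi_z)$.
\item The terms $y^b_{r,i}\bigl(2(v^b_{r,i}+y^b_{r,i-1}+y^b_{r,i-2})-1\bigr)$, by increasing $i$.
\item The terms $w^b_r\bigl(2(b\rho_r+\sum_iy^b_{r,i})-1\bigr)$.
\item The terms $v^b_{r,i}(2w_r^{1-b}-1)$.
\end{enumerate}
Let $f$ be a weighted sum of these terms.
Choose positive integer weights from last to first, each exceeding twice the sum of the largest absolute values of the later weighted terms.
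The preference of a variable is then decided by the first term that its flip changes.
Every variable has its own term, in which it multiplies an odd number, so there are no ties.

A control variable occurs in no term before its own, which gives (R1)--(R5).
A cell of $\M_r$ occurs first in the term of $u_{r,0}$ and next in term 3.
After those, a chain cell or reader occurs first in its own term, while a pump $v^b_{r,i}$ occurs in the term of $y^b_{r,i}$ and then in its own.
This gives (R6).

We check that there is no reciprocal sign epistasis.
Of two control variables, the earlier one in the list does not depend on the later one.
Cells of different memories do not depend on each other.
With the control variables fixed, the dependencies within a memory are acyclic, in this order: the blocked cells, $y^b_{r,1},\dots,y^b_{r,L}$, then $w^b_r$, then the pumps $v^{1-b}_{r,i}$.
The only control variable that depends on a cell $z\in\M_r$ is $u_{r,0}$.
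It does so only when $\rho_r=0$ and all other cells of $\M_r$ are $0$.
In that case $z$ prefers $0$ for both values of $u_{r,0}$.
By Proposition~\ref{prop:known}(a), the VCSP is directed.

Now fix $a$, and order the other variables as follows.
For $r=m,\dots,1$ take $\rho_r$, then the cells of $\M_r$ in the order just given, then the timer.
Put the turns last.
This order shows conditional smoothness, with resets and memories settling to $0$, and timers and turns to $1$.
Finally, delete $a$ and all $\rho_r,\theta_r,u_{r,0},u_{r,\ell},u_{r,2\ell},w_r^0,w_r^1$.
Then a chain cell has at most five neighbours, and every other variable has at most two.
\end{proof}

We describe both algorithms by \emph{schedules}.
A schedule gives each variable a discrete set of positive \emph{poll times}, with no two polls simultaneous.
A polled variable takes its preferred value.
The resulting changes form an ascent.
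If the polls are independent Poisson processes of rate one, this ascent is a run of \RA.

The \emph{test run} from time $t$ of one half of a memory is a separate copy of its pumps and chain that uses the same poll times.
It starts with all pumps $1$ and all chain cells $0$.
In it, pumps always prefer $0$ and $y_i$ prefers $v_i\vee y_{i-1}\vee y_{i-2}$.

\begin{definition}
A schedule is \emph{good} if the following hold for all $0\le t\le T:=50k\cdot2^m$.
\begin{enumerate}
\item[(G1)] Every variable is polled in $(t,t+k]$.
\item[(G2)] For each sequence $(u_{r,1},\dots,u_{r,\ell})$ or $(u_{r,\ell+1},\dots,u_{r,2\ell})$, the earliest time by which its members have been polled in order, starting after $t$, lies in $(t+5k,t+20k]$.
\item[(G3)] If $a$ is polled at $t$, then every test run from $t$ has a $1$ in its chain at each time in $[t+1,t+30k]$.
\end{enumerate}
\end{definition}

\begin{proposition}[Appendix~\ref{app:counter}]\label{prop:counter}
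There is an initial assignment from which every good schedule produces an ascent of at least $2^{m-1}$ steps.
\end{proposition}

\begin{proposition}[Appendix~\ref{app:good}]\label{prop:good}
For $k=1$, some round-robin schedule is good.
For $k=100m$, the Poisson schedule is good with probability $1-2^{-\Omega(m)}$.
\end{proposition}

Round-robin updating is $n$-bypass, since any $n$ consecutive steps span a poll of every variable.
So Propositions~\ref{prop:build}, \ref{prop:counter} and~\ref{prop:good} prove Theorem~\ref{thm:directed}.

\section{Inefficient local search in semismooth landscapes}\label{sec:semismooth}

The counter above spends a separate memory of size $\Theta(m)$ on each of its $m$ bits.
A general landscape can instead store the whole counter in one error-correcting code.

\begin{theorem}\label{thm:semismooth}
For every large $n$ there is a semismooth landscape on $n$ bits on which \RA, started at a uniformly random assignment, takes $2^{\Omega(n)}$ steps with probability $1-2^{-\Omega(n)}$.
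\end{theorem}

We begin with the landscape in which every variable prefers $0$, and reverse the edges inside a family of disjoint faces.
Reorienting faces is a tool of Schurr and Szab\'o~\cite{SS}.
Classifying assignments by the first set in a list that passes a threshold test, as we do, also occurs in the query lower bound of~\cite{BDM}.

It suffices to treat $n=150k$, since we can pad with independent variables that prefer $0$.
Index the variables by $\mathbb Z_3\times[50]\times[k]$, and identify an assignment with its set of ones.
A uniformly random word in $[50]^k$ agrees with a given word in more than $k/25$ positions with probability at most $\exp(-k/150)$, by Chernoff's bound.
Starting from the $50$ constant words, we can thus greedily choose at least $\exp(k/150)$ words $\omega^1,\omega^2,\dots$, any two of which agree in at most $k/25$ positions.
Put $N=\lfloor\exp(k/10^6)\rfloor$, $Z_0=\emptyset$, and
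\[
Z_t=\{(t\bmod3,\ \omega^{\lceil t/3\rceil}_j,\ j):j\in[k]\}\qquad(1\le t\le N+2).
\]
Each of these sets has size $k$, and two of them share at most $k/25$ elements.
Two of them are disjoint if their indexes differ modulo $3$ or are both at most $150$.

The \emph{phase} $\pi(z)$ of an assignment $z$ is the least $t\le N$ with $|z\cap Z_t|\ge k/10$, or $N+1$ if there is none.
Removing elements never lowers the phase.
Call $z$ \emph{active} if $t=\pi(z)\le N$ and $\pi(z\cup Z_{t+1})=t$.
In that case, because $Z_t\cap Z_{t+1}=\emptyset$, every assignment that agrees with $z$ outside $Z_{t+1}$ is also active with phase $t$.
We call this set of assignments an \emph{active face}.
The \emph{target} $\operatorname{tg}(z)$ is $Z_{\pi(z)+1}$ if $z$ is active, and $\emptyset$ otherwise.
Define
\[
f(z)=5n^2\pi(z)-2n\,|z\setminus Z_{\pi(z)+1}|\pm|z\cap Z_{\pi(z)+1}|,
\]
with the plus sign exactly when $z$ is active.

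\begin{proposition}\label{prop:target}
The set $\phi^+(z)$ is the symmetric difference $z\oplus\operatorname{tg}(z)$, and $f$ is semismooth.
\end{proposition}

\begin{proof}
Consider $z$ and $z'=z\cup\{i\}$ with $i\notin z$.
If they lie in a common active face, then $f(z')=f(z)+1$.
Otherwise $f(z)>f(z')$, for one of three reasons.
If the phases differ, then $\pi(z)>\pi(z')$ and the first term decides.
If both phases are $t$ and $i\notin Z_{t+1}$, then the second term decides.
If both phases are $t$ and $i\in Z_{t+1}$, then neither assignment is active and the third term decides.
So $i$ prefers $1$ exactly when it is in the target.

Every face has a peak. Suppose that $z$ and $z'$ are peaks of the same face.
Then each agrees with its own target on $z\oplus z'$.
In particular $z\setminus z'\subseteq\operatorname{tg}(z)$ and $z'\setminus z\subseteq\operatorname{tg}(z')$.
Changing variables inside the target does not change the target.
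Hence $\operatorname{tg}(z)=\operatorname{tg}(z\cap z')=\operatorname{tg}(z')$.
So $z$ and $z'$ agree on $z\oplus z'$, which means $z=z'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:semismooth}]
Put $b_t=0.05+150\cdot4^{1-t}$. Call $z$ \emph{$t$-ready} if
\[
\pi(z)=t,\qquad|z\cap Z_t|\ge0.45k,\qquad|z\setminus(Z_{t-1}\cup Z_t)|\le b_tk.
\]
A uniformly random assignment is $1$-ready with probability at least $1-\exp(-k/200)$.
We show that from a $t$-ready $z$ with $t<N$, \RA{} reaches a $(t+1)$-ready assignment with probability at least $1-3\exp(-k/750000)$.
By a union bound, it then visits all $N$ phases with probability $1-2^{-\Omega(k)}$.

First, $z$ is active.
We need $|(z\cup Z_{t+1})\cap Z_s|<k/10$ for every $s<t$.
If $Z_s$ is disjoint from $Z_{t+1}$, this follows from $\pi(z)=t$.
Otherwise $t\ge150$ and $s\equiv t+1\pmod 3$, so $Z_s$ is disjoint from $Z_{t-1}\cup Z_t$.
The intersection then has size at most $b_tk+k/25<k/10$.

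Every subset of $z\cup Z_{t+1}$ with at least $k/10$ elements in $Z_t$ is therefore active with phase $t$.
By Proposition~\ref{prop:target}, \RA{} flips the elements of $z\oplus Z_{t+1}$ in uniformly random order until fewer than $k/10$ elements of $Z_t$ remain.
Let $z'$ be the assignment reached at that point.

Generate the order by independent uniform labels in $[0,1]$, and call an element \emph{late} if its label exceeds $3/4$.
Since $\pi(z)=t$, we have $|z\cap Z_{t-1}|<k/10$, and so $|z\setminus(Z_t\cup Z_{t+1})|\le(b_t+0.1)k$.
Apply Hoeffding's inequality with deviation $k/100$ to three sets, each of size at most $150k$.
Each of the following then fails with probability at most $\exp(-k/750000)$:
\begin{itemize}
\item at least $(0.45/4-0.01)k>k/10$ elements of $z\cap Z_t$ are late;
\item at most $0.26k$ elements of $Z_{t+1}\setminus z$ are late;
\item at most $((b_t+0.1)/4+0.01)k\le b_{t+1}k$ elements of $z\setminus(Z_t\cup Z_{t+1})$ are late.
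\end{itemize}
Suppose that all three hold.
By the first, every element that is not late has been flipped when $z'$ is reached.
By the second, $|z'\cap Z_{t+1}|\ge0.74k$.
As $z'\subseteq z\cup Z_{t+1}$ and $|z'\cap Z_t|<k/10$, this gives $\pi(z')=t+1$.
By the third, $z'$ is $(t+1)$-ready.
\end{proof}

We do not claim that these landscapes have small VCSP representations or that they arise from linear programs.
By Theorem~\ref{thm:upper}, no sparse binary VCSP has the same improving moves.

\section{Conclusion and Future Work}

The efficiency of conditionally-smooth landscapes extends to larger domains and to strongly connected components of size $O(\log n)$.
For poly-bypass algorithms on directed VCSPs, and for \RA{} on semismooth landscapes, it extends to no larger components.
For \RA{} on sparse directed VCSPs, it extends to components of size $O((\log n/\log\log n)^2)$, but not to size $\omega(\log^2n)$.

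Two questions remain open.
The first is whether Theorem~\ref{thm:upper} holds without the degree bound.
On dense directed VCSPs, our results place the worst case of \RA{} only between $2^{\Omega(\sqrt n)}$ and $2^{O(n)}$.
The second is whether some other algorithm finds the peak of every directed VCSP in polynomial time.
Our instances are no obstacle to this, since they are solved by trying both values of the clock.

\appendix
\section{Ascents that count}\label{app:counter}

We prove Proposition~\ref{prop:counter}. Fix a good schedule. All times below are less than $T$.

\begin{lemma}\label{lem:memory}
Suppose that $a$ is polled at time $t$, when all pumps $v^b_{s,i}$ are $1$.
Suppose also that $a=b$ and $u_{s,0}=\theta_s=0$ throughout $[t,t')$, where $t'\le t+30k$.
Then $\M_s$ is nonempty throughout $[t,t')$, and all pumps $v^{1-b}_{s,i}$ are $1$ throughout $[t+3k,t')$.
\end{lemma}

\begin{proof}
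By (R6), the pumps and chain of half $b$ follow the same monotone rules as the test run from $t$.
So they are $1$ wherever the test run is.
By (G3), the test run has a $1$ in its chain from $t+1$ on.
It is not all zero before then, since it could never leave that state.
Thus $\M_s$ stays nonempty, and $w_s^b$ prefers $1$ from $t+k$ on.
By (G1), $w^b_s=1$ from $t+2k$ on, and the pumps of half $1-b$ are $1$ from $t+3k$ on.
\end{proof}

Let $2^{m-1}\le c<2^m$ have binary digits $c_1,\dots,c_m$, with $c_1$ least significant.
Let $r$ be the least index with $c_r=1$.
The run \emph{shows} $c$ at time $\sigma$ if at that time:
\begin{enumerate}
\item[(I1)] $u_{s,i}=c_s$ for all $s\ne r$ and all $i$, and $u_{r,i}=1$ exactly for $i\le\ell$;
\item[(I2)] $a=1$, $\rho_s=1$ exactly for $s<r$, and $\theta_s=0$ for all $s\ge2$;
\item[(I3)] if $c_s=1$ then $\M_s$ is empty; if $c_s=0$ and $s\ge2$, then all pumps $v^0_{s,i}$ are $1$ and remain so until the next poll of $a$.
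\end{enumerate}

The initial assignment satisfies (I1) and (I2) for $c=2^{m-1}$.
It has $w^1_s=v^0_{s,i}=1$ for $2\le s<m$ and all $i$, and every other variable is $0$.
By (G1) and (G2), $a$ is polled before $u_{m,2\ell}$ turns on.
Until that poll, each level $2\le s<m$ keeps $\rho_s=1$ and $u_{s,0}=\theta_s=0$, so its reader $w^1_s$ and its pumps $v^0_{s,i}$ stay $1$.
Thus the run shows $2^{m-1}$ at time $0$.

\begin{lemma}\label{lem:tick}
If the run shows $c<2^m-1$ at time $\sigma$, then it shows $c+1$ at some time $\sigma'\le\sigma+43k$, after at least $\ell$ further steps.
\end{lemma}

\begin{proof}
Let $r'$ be the least index with $c_{r'}=0$. Exactly one of $r$ and $r'$ equals $1$.
Call a level $s>r'$ with $c_s=0$ \emph{waiting}.
We first describe a modified run, in which we suppress the polls of $u_{s,0}$ for waiting $s$.
If $r'\ge2$, we also suppress the polls of $u_{r',0}$ during Stage 1.
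We then check that the suppressed polls would have changed nothing.
Throughout, recall that a memory stays empty while its $u_{s,0}$ is $1$.

\emph{Stage 1} lasts until the time $\sigma_1$ at which $u_{r,2\ell}$ turns on.
During this stage $\rho_s$ prefers $1$ exactly for $s<r$.
Also $u_{1,2\ell}=0$, so $\theta_s$ prefers $0$ for $s\ge2$.
None of these variables changes.
The only timer cells that change are $u_{r,\ell+1},\dots,u_{r,2\ell}$, which turn on in order.
(If $r'=1$, then $u_{1,0}$ is held at $0$ by $\rho_1=1$.)
By (G2), $\sigma+5k<\sigma_1\le\sigma+20k$.
The clock prefers $0$, and turns off at its next poll $\alpha\le\sigma+k$.

\emph{Stage 2} lasts until the time $\sigma_2$ at which $u_{r',0}$ turns on.
Every timer cell $u_{s,i}$ now equals $c_s$.
So the clock and all resets prefer $0$, and $\theta_s$ prefers $1$ exactly for $s\le r'$.
No timer changes before $\sigma_2$.
By (G1), unless the stage has already ended, $\rho_{r'}=0$ and $\theta_{r'}=1$ by $\sigma_1+k$, and $\M_{r'}$ is empty by $\sigma_1+2k$.
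Hence $\sigma_2\le\sigma_1+3k$.

\emph{Stage 3} lasts until the time $\sigma'$ at which $u_{r',\ell}$ turns on.
At $\sigma_2$ we have $\rho_{r'}=0$ and $\M_{r'}$ empty.
This persists, and the timers above level $r'$ do not change.
So timer $r'$ advances in order, and $\sigma_2+5k<\sigma'\le\sigma_2+20k$.
In (R1) and (R4), the contribution $2^{r'}$ of level $r'$ outweighs all lower levels together.
Hence the clock prefers $1$, and $\rho_s$ prefers $1$ exactly for $s<r'$.
Repeated use of (G1) shows the following.
\begin{itemize}
\item The clock turns on at some time $\beta\le\sigma_2+k$, and all resets have their preferred values by $\sigma_2+k$.
\item All timers below level $r'$ are zero by $\sigma_2+2k$.
\item We have $\theta_s=0$ for all $s\ge2$ by $\sigma_2+3k$, because $u_{1,2\ell}=0$.
\item For $2\le s<r'$, we have $w^1_s=1$ by $\sigma_2+4k$, and all $v^0_{s,i}=1$ by $\sigma_2+5k$.
\end{itemize}
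Let $\alpha'\le\sigma'+k$ be the first poll of $a$ after $\sigma'$.
By (G2), $u_{r',2\ell}$ is still $0$ at $\alpha'$, so the values just listed persist until then.
This proves (I1)--(I3) for $c+1$ at time $\sigma'$, apart from (I3) for the waiting levels.

Let $s$ be waiting.
Then $\theta_s=0$ throughout $[\sigma,\alpha']$, since $u_{r',2\ell}=0$.
By (I3), the pumps of half $0$ are $1$ until $\alpha$.
The clock is $0$ on $[\alpha,\beta)$, and $4k\le\beta-\alpha\le24k$.
By Lemma~\ref{lem:memory}, $\M_s$ stays nonempty and the pumps of half $1$ are $1$ at $\beta$.
The clock is $1$ on $[\beta,\alpha')$, where $\alpha'-\beta\le21k$ and $\sigma'-\beta\ge4k$.
By Lemma~\ref{lem:memory} again, $\M_s$ stays nonempty and the pumps of half $0$ are $1$ from $\sigma'$ to $\alpha'$.
This completes (I3).

If $r'\ge2$, then (I3) and Lemma~\ref{lem:memory} on $[\alpha,\sigma_1)$ likewise keep $\M_{r'}$ nonempty during Stage 1.
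So every suppressed poll was of a variable that was $0$ and preferred $0$.
The modified run and the true run therefore coincide up to $\alpha'$.
\end{proof}

Applying Lemma~\ref{lem:tick} $2^{m-1}-1$ times gives at least $(2^{m-1}-1)\ell\ge2^{m-1}$ steps. This proves Proposition~\ref{prop:counter}.

\section{Schedules that are good}\label{app:good}

We prove the two parts of Proposition~\ref{prop:good}.

\paragraph{Round-robin, with $k=1$.}
Order the variables with $a$ first, then each timer by decreasing index, then each chain by decreasing index, then the rest.
Poll the $j$th variable at times $j/n,\ 1+j/n,\ 2+j/n,\dots$, so that (G1) holds.
For (G2), the first of the ten cells is polled within time $1$, and each further cell takes time $1-1/n$.
The total lies in $(5,10]$.
For (G3), let $a$ be polled at $t$.
In a test run, $y_1$ is polled before $v_1$, so $y_1=1$ at $t+1$.
If $y_j=1$ at $t+j$, then $y_{j+1}$ is polled before $y_j$ is.
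So $y_{j+1}$ is set to $1$ while $y_j$ is still $1$, and it keeps this value until $t+j+1$.
Since $L>30$, (G3) follows.

\paragraph{Poisson polls, with $k=100m$.}
Condition (G1) holds if every variable is polled in each interval $(jk/2,(j+1)k/2]$ that starts before $T+k$.
Each of these requirements fails with probability $\exp(-k/2)$.

The completion time in (G2) is monotone in $t$.
So it suffices that it lies in $(t+6k,t+19k]$ for each integer $t\le T+1$.
For fixed $t$, the delay is a sum of $10k$ independent exponential variables of mean one.
By Chernoff's bound it leaves this range with probability at most $2\exp(-k)$.

For (G3), fix a time $t$ and a test run from $t$.
Let $G$ be the set of $i\le k$ such that $y_i$ is polled in $(t,t+1]$ and $v_i$ is not.
These cells $y_i$ are $1$ at $t+1$.
Each $i$ is in $G$ independently with probability $e^{-1}(1-e^{-1})>1/5$.
So $|G|\ge k/10$ except with probability $\exp(-k/50)$.

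By monotonicity, we may set all pumps and all chain cells outside $G$ to $0$ at time $t+1$.
We may also extend the chain to infinite length, since cells depend only on earlier cells.
Divide the ones into maximal groups in which consecutive ones are at distance at most $2$.
In each group, only the first member prefers $0$.
The two cells after its last member are $0$ and prefer $1$, and these cells are distinct for different groups.
So each change in the number of ones is an increase with conditional probability at least $2/3$.
By the gambler's ruin bound, the ones ever die out with probability at most $2^{-|G|}$.

The largest index that has held a $1$ since time $t+1$ starts at no more than $k$.
It grows by at most $2$ at a time, and only when one of the next two cells is polled.
Within time $30k$, it grows more than $120k$ times with probability at most $\exp(-20k)$.
Otherwise all ones stay within the first $241k\le L$ cells.
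Altogether, the test run violates (G3) with probability at most $3\exp(-k/50)$.

The polls of $a$ are independent of those of the memory cells, and their expected number up to time $T$ is $T$.
A union bound over all three conditions shows that the schedule fails to be good with probability at most
\[
O(nT)\exp(-k/50)=\mathrm{poly}(m)\,2^me^{-2m}=2^{-\Omega(m)}.
\]

\end{document}
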